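\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\e}{\epsilon}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Least Area Surfaces of Every Genus]{Least Area Surfaces of Every Genus Spanning Extreme Curves Are Embedded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Meeks and Yau proved that a least area disk spanning a curve on the boundary of a convex body in $\BR^3$ is embedded. We prove the same for least area surfaces of every prescribed genus. The result also holds for separating surfaces in mean convex $3$-manifolds, and for closed surfaces generating the second homology of a quasi-Fuchsian manifold. It follows from a form of Dehn's lemma for arbitrary genus with control of area: a singular surface in an orientable $3$-manifold which separates mod $2$ can be made embedded by cut and paste along its double curves, without raising its genus.
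\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Plateau problem for surfaces of prescribed genus, as solved by Douglas [Do] and Courant [Cu]. Their solutions are maps, and may have self-intersections. The question is whether this can happen when the boundary is an {\em extreme curve}, that is, when it lies on the boundary of a convex body.

For genus zero it cannot. After work of Gulliver--Spruck [GS], Tomi--Tromba [TT] and Almgren--Simon [AS], Meeks and Yau proved that least area disks and planar domains with extreme boundary are embedded [MY1], [MY2]. Their theorem underlies much of the later theory, for instance Coskunuzer's mean convex hulls and his generic uniqueness theorem for least area disks [Co]. Surfaces which minimize area with no restriction on the genus are embedded as well, by the regularity theory for currents; see [HS].

For a fixed genus $g\geq 1$ the question has, as far as we know, remained open. The closest result is that of Almgren and Simon, who found a surface of least area among the {\em embedded} surfaces of genus $g$ ([AS]; see also [Jo2]). This leaves the possibility that a self-intersecting surface of genus $g$ has smaller area. We settle the question in all genera.\\

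\noindent\textbf{Theorem 4.4.} Let $\Gamma$ be a finite union of disjoint rectifiable Jordan curves on the boundary of a convex body in $\BR^3$. Then, for every $g\geq 0$, every least area surface of genus $g$ spanning $\Gamma$ is embedded.\\

One-sided surfaces do not lower the area either.\\

\noindent\textbf{Corollary 4.5.} Let $\Gamma$ be a rectifiable extreme Jordan curve and let $g\geq0$. Then $\Gamma$ bounds an embedded minimal surface of genus at most $g$ which has least area among all Lipschitz maps spanning $\Gamma$ of connected surfaces with $\chi\geq -2g$, orientable or not.\\

Both results rest on a topological theorem. In its statement a cross-cap counts as half a handle, and {\em separating} means trivial in $H_2(M,\partial M;\BZ_2)$.\\

\noindent\textbf{Theorem 3.5(a).} Let $f:\Sigma\to M$ be a separating generic map of a compact surface into a compact orientable Riemannian $3$-manifold, and let $\e>0$. Then there is a properly embedded orientable surface $S$, with the same boundary and $\BZ_2$-homology class as $f$, whose genus is at most that of $\Sigma$ and whose area is at most $|f|+\e$. It can be chosen to agree with $f(\Sigma)$ outside any given neighborhood of the singular set.\\

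This theorem does not depend on the ambient geometry, so it also gives the following.\\

\noindent\textbf{Theorem 5.1.} Let $\Omega$ be a mean convex domain and let $\Gamma\subset\partial\Omega$ be a finite union of disjoint smooth Jordan curves. Let $f$ be a separating surface of genus $g$ spanning $\Gamma$ which has least area in its $\BZ_2$-homology class. Then either $f$ lies in $\partial\Omega$, or $f$ is embedded.\\

\noindent\textbf{Theorem 5.2.} Let $R$ be a closed oriented surface and let $M=R\times\BR$ have any Riemannian metric, for example a quasi-Fuchsian one. Then a surface of least area among the closed surfaces of genus $g$ homologous to $R$ is embedded.\\

When $g$ is the genus of $R$, Theorem 5.2 is due to Freedman, Hass and Scott [FHS]. Gabai [Ga] proved by means of foliations that singular surfaces cannot have lower genus than embedded ones, but his theorem gives no bound on the area of the embedded surface.

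The difficulty in positive genus is this. Cut and paste along all the double curves preserves area, but it can split off spheres and so raise the genus of the rest. For disks, Meeks and Yau get around this with the tower of coverings of Papakyriakopoulos [Pa] and Shapiro--Whitehead [SW]. At the top of the tower the disk separates its regular neighborhood, and its two sides are embedded competitors. A surface with handles may fail to separate at the top, and then there are no such competitors. Our new step is Lemma 3.1. It shows that, as long as one side of the surface has too large a genus, there is a double cover in which the surface lifts {\em and still separates}.

Section 2 collects definitions and standard facts. Section 3 contains the topological theorem. Extreme curves in $\BR^3$ are treated in Section 4, and Riemannian manifolds in Section 5. Section 6 discusses the hypotheses.

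\section{Preliminaries}

Homology has $\BZ_2$ coefficients unless we say otherwise, and all $3$-manifolds are orientable. The area of a map $f$, counted with multiplicity, is written $|f|$.

\begin{defn}
Let $\Sigma$ be a compact surface, possibly disconnected or nonorientable, with $k$ components and $m$ boundary circles. Let $\wh\Sigma$ be $\Sigma$ with its boundary capped off by disks. The {\em genus} of $\Sigma$ is
\begin{equation}\label{genus}
g(\Sigma)=\tfrac12\dim H_1(\wh\Sigma)=k-\tfrac12(\chi(\Sigma)+m).
\end{equation}
For orientable $\Sigma$, this is the sum of the genera of the components.
\end{defn}

\begin{defn}
A continuous map of $\Sigma$ {\em spans} $\Gamma$ if it takes $\partial\Sigma$ homeomorphically onto $\Gamma$. No orientation of $\Gamma$ is prescribed. Two maps spanning $\Gamma$ are {\em homologous} if together they form a null-homologous $2$-cycle.

For a finite union $\Gamma\subset\BR^3$ of disjoint rectifiable Jordan curves, $a_g(\Gamma)$ is the infimum of the areas of Lipschitz maps spanning $\Gamma$ whose domain is orientable and has genus at most $g$. A {\em least area surface of genus $g$} is a map $f$ of a compact connected bordered Riemann surface of genus $g$ which spans $\Gamma$, is conformal and harmonic in the interior, and has $|f|=a_g(\Gamma)$. It is {\em embedded} if it is injective and is an immersion in the interior.
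\end{defn}

Thin tubes join components and add handles at an arbitrarily small cost in area. So $a_g(\Gamma)$ is also the infimum over maps of the connected orientable surface of genus exactly $g$.

\begin{lem}$[Do],[Cu],[Jo1]$\label{exist}
Let $\Gamma\subset\BR^3$ be a rectifiable Jordan curve. If $g=0$ or $a_g(\Gamma)<a_{g-1}(\Gamma)$, then there is a least area surface of genus $g$ spanning $\Gamma$.
\end{lem}

We call a map {\em locally minimizing} if its area cannot be lowered by changing it on a small disk within a small ball. Part (a) of the next lemma says that such a map has no true branch points; see also [Wh].

\begin{lem}$[Os],[Gu],[FHS]$\label{local}
Let $M$ be a Riemannian $3$-manifold.

(a) Let $f$ be a nonconstant, locally minimizing, conformal harmonic map of a connected surface into $M$. Then every interior point has a neighborhood on which $f$ is a covering, possibly branched at that point, of an embedded minimal disk.

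(b) Two embedded minimal disks with a common interior point either coincide near that point, or meet transversally at points arbitrarily close to it.
\end{lem}

\begin{defn}
A smooth map $h:\Sigma\to N$ into a compact $3$-manifold is {\em generic} if the following hold.
\begin{itemize}
\item $h^{-1}(\partial N)=\partial\Sigma$, and near $\partial\Sigma$ the map is an embedding transverse to $\partial N$.
\item Near each interior point of its image, $h$ is modeled on one, two or three coordinate planes, or on the Whitney umbrella $(u,v)\mapsto(u,v^2,uv)$.
\end{itemize}
The double points, triple points and umbrella points form a finite graph $\Sing(h)$. The triple points and umbrella points are its {\em vertices}, and $v(h)$ is their number. Let $d(h)$ be the number of components of the space of unordered pairs $\{a,b\}$ with $a\neq b$ and $h(a)=h(b)$. Each component traces a {\em double curve} in $\Sing(h)$, which runs straight through the triple points. The {\em complexity} of $h$ is $(v(h),d(h))$, ordered lexicographically.
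\end{defn}

\begin{defn}
A map $h:(\Sigma,\partial\Sigma)\to(N,\partial N)$ is {\em separating} if $h_*[\Sigma]=0$ in $H_2(N,\partial N)$.
\end{defn}

By duality, a generic map is separating exactly when every loop in general position meets it an even number of times. Equivalently, the components of $N-h(\Sigma)$ can be colored black and white so that the color changes across each sheet. If $H_1(N)=0$, then every map is separating. A separating embedded surface is two-sided, and hence orientable.

To measure the area gained by cut and paste, fix coordinates $(x,y,z)$ on a neighborhood of a cylinder $C_1$ in the interior of a Riemannian $3$-manifold, where
$$C_s=\{x^2+y^2\leq s^2,\ |z|\leq1\}.$$

\begin{defn}
A map {\em crosses itself in} $C_s$ if, over some neighborhood of $C_s$, it consists of exactly two smoothly embedded sheets, namely $\{x=0\}$ and $\{y=0\}$.
\end{defn}

\begin{lem}$[Wn]$\label{generic}
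Let $M$ be a compact Riemannian $3$-manifold, let $f:\Sigma\to M$ be a Lipschitz map spanning a smooth, possibly empty, $1$-manifold $\Gamma\subset\partial M$, and let $\e>0$. Then there is a generic map $f':\Sigma\to M$ spanning $\Gamma$, homologous to $f$, with $|f'|\leq|f|+\e$. If $f$ crosses itself in $C_s$, then we can arrange that $f'$ does too.
\end{lem}

\begin{proof}
Attach to $f$ a homotopy within $\Gamma$ from $f|_{\partial\Sigma}$ to a diffeomorphism. This adds no area. Push the map a distance $t$ into $M$ along a collar of $\partial M$, and attach $\Gamma\times[0,t]$. Then smooth the map, and put it in general position by Whitney's theorem. Each step changes the area and the image arbitrarily little, and none of them needs to change the map near $f^{-1}(C_s)$.
\end{proof}

The planes $\{x=0\}$ and $\{y=0\}$ cut $C_s$ into four closed quadrants. For a quadrant $Q$, let $F_Q$ be the union of its two faces lying in these planes. The next lemma is the roundoff of [MY1], with the size of the gain recorded.

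\begin{lem}\label{round}
There are $\kappa,s_0>0$, depending only on the metric in the given coordinates, with the following property. For $s\leq s_0$ and each quadrant $Q$ of $C_s$, there is a diffeomorphism $\Phi$, supported in the interior of $C_s$, which maps $Q-\{x=y=0\}$ into itself and satisfies $|\Phi(F_Q)|\leq|F_Q|-\kappa s$.
\end{lem}

\begin{proof}
Take $Q=\{x,y\geq0\}$. Along the axis, let $V(z)$ be the sum of the inward unit conormals of the two faces. Its $x$ and $y$ components are positive. Fix nonnegative bump functions $\alpha,\beta$, supported in $(-1,1)$ and equal to $1$ near $0$. For a small $\theta>0$, define in coordinates
$$\Phi=\mathrm{id}+Y,\qquad Y=\theta s\,\alpha(z)\,\beta\big(\sqrt{x^2+y^2}/s\big)\,V(z).$$
We have $|Y|+|DY|=O(\theta)$ uniformly in $s$, so $\Phi$ is a diffeomorphism. It does not decrease $x$ or $y$. Since $|F_Q|=O(s)$, the first variation formula and Taylor's theorem give
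$$|\Phi(F_Q)|-|F_Q|=-\theta s\int_{\rm axis}\alpha|V|^2+O(\theta s^2)+O(\theta^2s).$$
Now fix $\theta$ and $s_0$ small.
\end{proof}

From now on, $C_s$ always denotes a cylinder with $s\leq s_0$.

\section{Desingularizing Separating Surfaces}

We will remove the singularities of a separating generic map a few at a time, never raising the genus. Suppose that we resolve all the double curves toward the white regions. The result is a copy of the white side of a regular neighborhood of the image. If its genus is too large, then the neighborhood has so much cohomology that we can pass to a double cover in which the map has fewer double curves and still separates. So we reach a covering in which some resolution is admissible. We carry it out there and project it down.

The following lemma provides the covers.

\begin{lem}\label{cover}
Let $N$ be a compact $3$-manifold with $\partial N=B\sqcup W$, where $B$ and $W$ are closed surfaces. Let $h:\Sigma\to N$ be a map of a closed surface with $h_*[\Sigma]=[B]$ in $H_2(N)$. If $g(W)>g(\Sigma)$, then there is a nontrivial double cover $\wt N\to N$ and a separating lift $\wt h:\Sigma\to\wt N$ of $h$.
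\end{lem}

\begin{proof}
Let $P=\Sigma\sqcup B$, and let $\phi:P\to N$ be $h$ on $\Sigma$ and the inclusion on $B$. Thus $\phi_*[P]=0$. Put
$$K=\ker\big(\phi^*:H^1(N)\to H^1(P)\big),\qquad I=\operatorname{coker}\big(H_2(\partial N)\to H_2(N)\big).$$

\textbf{Step 1: $\dim K>\dim I$.}
By duality, the kernel of $H_1(\partial N)\to H_1(N)$ has dimension $g(B)+g(W)$. The exact sequence of $(N,\partial N)$ then gives
$$\dim H^1(N)=\dim H_2(N,\partial N)=\dim I+g(B)+g(W).$$
For $u,u'\in H^1(N)$ we have $\langle\phi^*u\smile\phi^*u',[P]\rangle=\langle u\smile u',\phi_*[P]\rangle=0$. So the image of $\phi^*$ is isotropic for the nondegenerate cup pairing on $H^1(P)$, and its dimension is at most $g(\Sigma)+g(B)$. Hence
$$\dim K\geq\dim I+g(W)-g(\Sigma)>\dim I.$$

\textbf{Step 2: A linear map $K\to I$.}
We use singular chains. For a simplex $\sigma$ with vertices $v_0,\dots,v_n$, a $0$-cochain $\eta$ and a $1$-cochain $\omega$, the cap products are
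$$\sigma\frown\eta=\eta(\sigma(v_0))\,\sigma,\qquad \sigma\frown\omega=\omega(\sigma|_{[v_0,v_1]})\,\sigma|_{[v_1,\dots,v_n]}.$$
Fix a fundamental cycle $\zeta$ of $P$ and a $3$-chain $q$ in $N$ with $\partial q=\phi_*\zeta$. For each element of a basis of $K$, choose a representing cocycle $\omega$ and a $0$-cochain $\eta$ on $P$ with $\delta\eta=\phi^*\omega$. Extend these choices linearly to $K$, and put
$$e(\omega)=q\frown\omega+\phi_*(\zeta\frown\eta).$$
This is a $2$-cycle, because $\partial e(\omega)=\phi_*(\zeta\frown\phi^*\omega)+\phi_*(\zeta\frown\delta\eta)=0$. So $e$ defines a linear map $K\to I$. By Step 1, there is a nonzero class $[\omega]\in K$ for which $e(\omega)$ is homologous to a cycle in $\partial N$. Fix this $\omega$ and its $\eta$.

\textbf{Step 3: The lift.}
Let $\wt N\to N$ be the double cover given by $[\omega]$, with deck transformation $\tau$. It has a section $\lambda$, not continuous, with the following property: the lift of any path $\gamma$ which starts at $\lambda(\gamma(0))$ ends at $\tau^{\omega(\gamma)}\lambda(\gamma(1))$. Indeed, every section defines in this way a cocycle in the class $[\omega]$, and by changing the section we can add any coboundary.

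For a simplex $\sigma$ in $N$, let $\lambda\sigma$ be the lift with first vertex $\lambda(\sigma(v_0))$, and let $T\sigma$ be the sum of the two lifts. Then $T$ is a chain map. The boundary of $\lambda\sigma$ can differ from $\lambda\partial\sigma$ only in the face opposite to $v_0$, so
$$\partial\lambda\sigma=\lambda\partial\sigma+T(\sigma\frown\omega).$$
Define $\wt\phi(a)=\tau^{\eta(a)}\lambda(\phi(a))$. Since $\delta\eta=\phi^*\omega$, this map is compatible with path lifting, so it is a continuous lift of $\phi$. For a simplex $\sigma$ in $P$ we have $\wt\phi_*\sigma=\lambda\phi_*\sigma+T\phi_*(\sigma\frown\eta)$. Therefore
$$\wt\phi_*\zeta=\lambda\partial q+T\phi_*(\zeta\frown\eta)=\partial\lambda q+Te(\omega).$$
The right side is homologous to a cycle in $\partial\wt N$, and $\wt\phi(B)\subset\partial\wt N$. Hence $\wt h=\wt\phi|_\Sigma$ is separating.
\end{proof}

Next we describe the cut and paste operation. Let $M$ be a compact Riemannian $3$-manifold and let $f:\Sigma\to M$ be generic.

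\begin{defn}
A {\em lift} of $f$ is a generic map $h:\Sigma\to N$ into a compact $3$-manifold, together with an immersion $p:N\to M$ such that $p\circ h=f$.
\end{defn}

Since $p$ is locally injective, the pairs of points identified by $h$ form an open and closed subset of the pairs identified by $f$. So $p$ maps $\Sing(h)$ onto a union of double curves of $f$. It does so injectively, because a point has at most three preimages under $f$, and an umbrella point has only one. Hence $p$ is an embedding on a neighborhood of $\Sing(h)$.

\begin{defn}
Let $h$ be a separating lift of $f$, and color the complement of $X=h(\Sigma)$. Let $G$ be a nonempty union of connected components of $\Sing(h)$. Let $U$ be a thin regular neighborhood of $G$, made of small balls around the vertices and thinner tubes around the edges and circles. The circles $X\cap\partial U$ divide $\partial U$ into a black part and a white part. Remove $h^{-1}(\inte U)$ from $\Sigma$, glue in the white part of $\partial U$, and round the corners. This gives a surface $\Sigma'$ and a map $h':\Sigma'\to N$. We call $f'=p\circ h':\Sigma'\to M$ the {\em white resolution} along $G$. The {\em black resolution} is defined in the same way.
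\end{defn}

\begin{lem}\label{complexity}
Let $\e>0$. If $U$ is thin enough, then a resolution $f'$ is generic, has the same boundary as $f$, is homologous to $f$, has smaller complexity than $f$, and satisfies $|f'|\leq|f|+\e$.
\end{lem}

\begin{proof}
The area of $p(\partial U)$ can be made arbitrarily small. The maps $f$ and $f'$ differ by the boundary of the image of the white, or black, part of $U$, so they are homologous.

The part of $\Sigma$ away from $h^{-1}(U)$ enters $p(U)$ only near those triple points of $f$ which come from double points of $h$ in $G$. At such a point the third sheet of $f$ cuts across the tube $p(U)$. We take the tube to be a product in the standard chart of the triple point. Then the third sheet meets the new surface transversally, in ordinary double arcs. So $f'$ is generic and has no vertex in $p(U)$.

If $p(G)$ contains a vertex of $f$, it follows that $v(f')<v(f)$. Otherwise $p(G)$ is a union of circles which are connected components of $\Sing(f)$. These circles disappear and the rest of $\Sing(f)$ is unchanged, so $v(f')=v(f)$ and $d(f')<d(f)$.
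\end{proof}

The next two lemmas control the genus of a resolution.

\begin{lem}\label{circle}
If $G$ is a single circle with no vertices, then one of the two resolutions along $G$ has $g(\Sigma')\leq g(\Sigma)$.
\end{lem}

\begin{proof}
Here $U$ is a solid torus, and $X$ meets each meridian disk in a cross. Since $N$ is orientable, the monodromy of the cross is a rotation. It preserves the colors of the quadrants, so its angle is $0$ or $\pi$. The pieces removed and inserted are annuli and M\"obius bands, so $\chi(\Sigma')=\chi(\Sigma)$. By (\ref{genus}), it is enough to find a resolution with no more components than $\Sigma$. Let $\Sigma^\circ=\Sigma-h^{-1}(\inte U)$.

If the angle is $\pi$, then $\Sigma^\circ$ has two new boundary circles. In $\Sigma$ each is capped by a M\"obius band, and in $\Sigma'$ they are joined by an annulus. So the number of components does not increase.

If the angle is $0$, then there are four new circles $c_1,c_2,c_3,c_4$, in cyclic order on $\partial U$. They are joined by annuli according to the pairing $(13)(24)$ in $\Sigma$, and according to $(12)(34)$ and $(23)(41)$ in the two resolutions. In each of these three surfaces, the circles lie in one component or in two. If they lie in one component of some resolution, we choose that resolution. If they lie in two components of both resolutions, then no two of them lie in the same component of $\Sigma^\circ$. In that case they lie in two components of $\Sigma$ as well, and either resolution will do.
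\end{proof}

\begin{lem}\label{full}
Let $h$ be a separating lift of $f$, and let $\Sigma'$ be the domain of the white resolution along $G=\Sing(h)$. If $g(\Sigma')>g(\Sigma)$, then $h$ has a separating lift $\wt h$, to a double cover of a regular neighborhood of $h(\Sigma)$, with $d(\wt h)<d(h)$.
\end{lem}

\begin{proof}
Put $\Gamma=h(\partial\Sigma)$. The embedded surface $X-\inte U$ has a black side and a white side. So $X$ has a regular neighborhood
$$N_0=U\cup\big((X-\inte U)\times[-1,1]\big),$$
where we take the positive direction to be white. The curves $\Gamma$ divide $\partial N_0$ into a black surface $B$ and a white surface $W$. Up to collars, $W$ is the union of $(X-\inte U)\times\{1\}$ and the white part of $\partial U$. Thus $W$ is homeomorphic to $\Sigma'$.

Form $\wh N$ by attaching a $2$-handle to $N_0$ along each annulus of $\Gamma\times[-1,1]$. Extend $h$ to $\wh h:\wh\Sigma\to\wh N$ by the core disks of the handles. Then $\partial\wh N=\wh B\sqcup\wh W$. The black part of $N_0$, together with the black halves of the handles, gives a homology between $\wh h$ and $\wh B$. Also $g(\wh W)=g(\Sigma')>g(\wh\Sigma)$. By Lemma \ref{cover}, $\wh h$ has a separating lift to a nontrivial double cover of $\wh N$.

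Restrict this cover to $N_0$, and let $\wt h$ be the resulting lift of $h$. Loops in the restricted cover miss the core disks, so they meet $\wt h$ an even number of times. Hence $\wt h$ is separating. The restricted cover is nontrivial, because $H^1(\wh N)\to H^1(N_0)$ is injective.

Suppose that $d(\wt h)=d(h)$. Then $\wt h$ identifies every pair of points that $h$ identifies, so $\wt h(\Sigma)$ projects homeomorphically onto $X$. The cover is then trivial over $X$. Since $X$ is a deformation retract of $N_0$, this is a contradiction.
\end{proof}

\begin{thm}\label{dehn}
Let $M$ be a compact orientable Riemannian $3$-manifold, let $f:\Sigma\to M$ be a separating generic map, and let $\e>0$.

(a) There is a properly embedded orientable surface $S$ with $\partial S=f(\partial\Sigma)$, homologous to $f$, such that $g(S)\leq g(\Sigma)$ and $|S|\leq|f|+\e$. It can be chosen to agree with $f(\Sigma)$ outside any given neighborhood of $\Sing(f)$.

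(b) If $f$ crosses itself in $C_s$, then there is a surface $S$ as in the first sentence of (a) with $|S|\leq|f|-\kappa s+\e$, where $\kappa$ is the constant of Lemma \ref{round}.
\end{thm}

\begin{proof}
We use induction on the complexity. If $f$ is an embedding, there is nothing to prove. Otherwise, consider the separating lifts of $f$ which are not embeddings; $f$ itself is one of them. Choose such a lift $h$ with $d(h)$ as small as possible. We claim that some resolution defined by $h$ has $g(\Sigma')\leq g(\Sigma)$.

If $h$ has no vertex, then $\Sing(h)$ is a union of disjoint circles, and the claim follows from Lemma \ref{circle}. Suppose that $h$ has a vertex. Then no lift of $h$ to a double cover is an embedding: an umbrella lifts to an umbrella, and two of the three sheets at a triple point must still meet. By Lemma \ref{full} and the choice of $h$, the white resolution along all of $\Sing(h)$ has $g(\Sigma')\leq g(\Sigma)$. This proves the claim.

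Let $f'$ be this resolution, taken along $G$ with a very thin $U$. By Lemma \ref{complexity}, it is a separating generic map of smaller complexity, with $|f'|\leq|f|+\e/2$. It agrees with $f$ away from $p(G)$. So (a) follows by induction.

For (b), recall that $p(G)$ is a union of double curves of $f$. So it either misses $C_s$ or contains the axis of $C_s$. In the first case $f'$ still crosses itself in $C_s$, and (b) follows by induction.

In the second case, take $p(U)$ to be a round tube in $C_s$. Then $f'$ meets $C_s$ in exactly two disks, which lie in opposite quadrants and miss the axis. The disk in the quadrant $Q$ differs from $F_Q$ by pieces of arbitrarily small area. Apply to this disk the diffeomorphism $\Phi$ of Lemma \ref{round}, which does not depend on $U$. The two disks stay disjoint. We get a generic map $f''$, homotopic to $f'$ and with the same singular set, such that $|f''|\leq|f|-\kappa s+\e/2$ when $U$ is thin. Now apply (a) to $f''$.
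\end{proof}

\begin{rmk}
The intermediate surfaces in this induction may be disconnected or nonorientable, even when $\Sigma$ is neither. This is the reason for working with the genus (\ref{genus}).
\end{rmk}

\section{Embeddedness for Extreme Curves}

Theorem \ref{dehn}(b) shows that a least area surface cannot cross itself. To deduce embeddedness, we have to allow nonsmooth boundaries, many sheets passing through one arc, and sheets which coincide. We take these in turn.

Let $\Omega\subset\BR^3$ be a compact convex set with nonempty interior, and let $\Gamma\subset\partial\Omega$ be a finite union of disjoint rectifiable Jordan curves.

\begin{lem}\label{rough}
Let $g\geq0$ be an integer, and let $f:\Sigma\to\Omega$ span $\Gamma$, where $g(\Sigma)\leq g+\frac12$. Assume that $f$ is Lipschitz, or that it is smooth in the interior and harmonic on conformal annuli adjacent to $\partial\Sigma$. Then $a_g(\Gamma)\leq|f|$. If $f$ crosses itself in $C_s\subset\inte\Omega$, then $a_g(\Gamma)\leq|f|-\kappa s$.
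\end{lem}

\begin{proof}
We use two elementary facts. First, consider two Lipschitz closed curves of length at most $L$ which are uniformly closer than $\rho$ after a change of parameter. They are joined, within their $\rho$-neighborhood, by a Lipschitz annulus of area at most $\rho L$. To see this, reparametrize by a homotopy of zero area, and then join corresponding points by segments.

Second, suppose that a harmonic map on $\{r_0<|w|<1\}$ extends continuously to $|w|=1$ with values of bounded variation. Then the images of the circles $|w|=r$ have bounded length as $r\to1$. This holds for the Poisson integral of the boundary values, and the difference extends across $|w|=1$ by reflection.

By the second fact, applied to a Riemann map, a rectifiable Jordan curve on the round sphere is a uniform limit of smooth Jordan curves of bounded length. Choose smooth convex bodies $\Omega_n\supset\Omega$ converging to $\Omega$. Radial projection from an interior point identifies $\partial\Omega$ and all $\partial\Omega_n$ with the round sphere, with uniform bi-Lipschitz constants. So there are smooth embedded $1$-manifolds $\Gamma_n\subset\partial\Omega_n$ of bounded length which converge uniformly to $\Gamma$.

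If $f$ is Lipschitz, put $\Sigma_n=\Sigma$. Otherwise let $\Sigma_n$ be $\Sigma$ with the collars $\{|w|>1-1/n\}$ removed. The curves $f(\partial\Sigma_n)$ have bounded length and converge to $\Gamma$. Join them to $\Gamma_n$ by annuli as above. This gives Lipschitz maps $f_n:\Sigma\to\Omega_n$ spanning $\Gamma_n$, with $|f_n|\leq|f|+o(1)$. If $f$ crosses itself in $C_s$, then so does $f_n$ for large $n$.

Since $\Omega_n$ is a ball, $f_n$ is separating. Lemma \ref{generic} and Theorem \ref{dehn} give orientable surfaces $S_n$ spanning $\Gamma_n$, of area at most $|f|+o(1)$, or at most $|f|-\kappa s+o(1)$ when there is a crossing. The genus of $S_n$ is an integer, so it is at most $g$. Finally, join $\Gamma_n$ to $\Gamma$ by annuli of area $o(1)$.
\end{proof}

The next lemma isolates two sheets from the others at a cost of second order. It is a variant of the perturbation argument of [MY1] and [FHS].

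\begin{lem}\label{dichotomy}
Let $\Sigma$ be a connected Riemann surface, and let $f:\inte\Sigma\to M$ be a proper, nonconstant, locally minimizing, conformal harmonic map into a Riemannian $3$-manifold without boundary. Then one of the following holds.

(i) $f$ is a branched covering of an embedded surface $F\subset M$.

(ii) There are coordinates as in Section 2, a constant $c>0$, and smooth maps $f_t$ for small $t>0$, such that $f_t$ crosses itself in $C_{ct}$ and $|f_t|\leq|f|+O(t^2)$. The maps $f_t$ are obtained from $f$ by a compactly supported homotopy.
\end{lem}

\begin{proof}
By Lemma \ref{local}(a) and properness, the fibers of $f$ are finite, the branch values are discrete, and the image is locally a finite union of embedded minimal disks. If at every point of the image these disks coincide near the point, then (i) holds.

Otherwise, by Lemma \ref{local}(b), two of the disks meet transversally along an arc $\gamma$. Shorten $\gamma$ so that it avoids the branch values, and so that $f$ consists of embedded sheets $D_1,\dots,D_k$ over a neighborhood of $\gamma$, with $D_1$ and $D_2$ the given pair. If some $D_i$ does not contain $\gamma$, pass to a subarc which misses $D_i$, and shrink the neighborhood. After finitely many such steps, every remaining sheet contains $\gamma$.

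Choose coordinates centered at a point of $\gamma$ in which $D_1=\{x=0\}$ and $D_2=\{y=0\}$. Choose a constant vector $E$ transverse to all the $D_i$ at the origin. In a small ball $O$, each $D_i$ is a graph of bounded slope in the direction $E$. Let $\psi_t$ be the flow of a vector field which is compactly supported in $O$ and equals $E$ on a smaller open ball $O'$ about the origin. Rescale the coordinates so that $C_1\subset O'$.

Define $f_t$ by moving the sheets $D_3,\dots,D_k$, if there are any, by $\psi_t$. These sheets are minimal, so the area changes by $O(t^2)$. Near $C_1$ we have $\psi_t(D_i)=D_i+tE$, which is at coordinate distance at least $2ct$ from $D_i$ for some $c>0$. Since $D_i$ contains the axis, $f_t$ crosses itself in $C_{ct}$.
\end{proof}

\begin{lem}\label{degree}
Let $\Sigma$ be a compact connected Riemann surface with nonempty boundary, and let $N$ be a convex body or a compact Riemannian $3$-manifold. Let $f:\Sigma\to N$ be continuous, injective on $\partial\Sigma$, with $f^{-1}(\partial N)=\partial\Sigma$. If $f|_{\inte\Sigma}$ is a conformal branched covering of an embedded surface $F$, then $f$ is embedded.
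\end{lem}

\begin{proof}
Let $u$ be continuous on $\Sigma$ and harmonic in the interior. For $a\in F$, put
$$w(a)=\max_{f^{-1}(a)}u-\min_{f^{-1}(a)}u .$$
The function $w$ is continuous. Away from the discrete set of branch values, it is locally a maximum of differences of harmonic functions. So $w$ is subharmonic on $F$.

If $a$ leaves every compact subset of $F$, then it approaches $f(\partial\Sigma)$. Each point of $f(\partial\Sigma)$ has exactly one preimage in $\Sigma$, so the diameter of $f^{-1}(a)$ tends to $0$, and $w(a)\to0$. By the maximum principle, $w\equiv0$.

Thus every such $u$ is constant on the fibers of $f$. These functions separate the points of $\Sigma$, since they include the real parts of the holomorphic functions on an open Riemann surface containing $\Sigma$. Hence $f$ is injective, and an injective branched covering has no branch points.
\end{proof}

\begin{thm}\label{main}
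Let $\Gamma$ be a finite union of disjoint rectifiable Jordan curves on the boundary of a convex body $\Omega\subset\BR^3$. Then, for every $g\geq0$, every least area surface of genus $g$ spanning $\Gamma$ is embedded.
\end{thm}

\begin{proof}
Let $f:\Sigma\to\BR^3$ be such a surface. Assume first that $\Gamma$ is not contained in a plane. The maximum principle, applied to supporting linear functions of $\Omega$, gives $f(\inte\Sigma)\subset\inte\Omega$. So Lemma \ref{dichotomy} applies with $M=\inte\Omega$. In case (ii), Lemma \ref{rough} gives
$$|f|=a_g(\Gamma)\leq|f_t|-\kappa ct\leq|f|-\kappa ct+O(t^2),$$
which is false for small $t$. So case (i) holds, and $f$ is embedded by Lemma \ref{degree}.

If $\Gamma$ lies in a plane, then so does $f$, and $f$ is holomorphic for one orientation of the plane. Let $A$ be the set of points enclosed by an odd number of components of $\Gamma$. By the argument principle, $f$ covers $A$. The set $A$ is a union of planar domains with boundary $\Gamma$, so approximating $\Gamma$ by smooth planar curves as in Lemma \ref{rough} gives $|f|\leq a_0(\Gamma)\leq|A|$. Hence, almost everywhere, $f$ has multiplicity $1$ on $A$ and $0$ off $A$. Since $f$ is open on $\inte\Sigma$, it maps $\inte\Sigma$ injectively into $A$, and so it is embedded.
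\end{proof}

\begin{rmk}
If $\Gamma$ is smooth, then $f$ is smooth up to the boundary [Hi]. The Hopf lemma for a supporting linear function then shows, for nonplanar $\Gamma$, that $df\neq0$ on $\partial\Sigma$. So $f$ is a smooth embedding of the compact surface $\Sigma$.
\end{rmk}

\begin{cor}
Let $\Gamma$ be a rectifiable extreme Jordan curve and let $g\geq0$. Then $\Gamma$ bounds an embedded minimal surface of genus at most $g$ which has least area among all Lipschitz maps spanning $\Gamma$ of connected surfaces with $\chi\geq-2g$, orientable or not.
\end{cor}

\begin{proof}
Let $g'$ be the least integer with $a_{g'}(\Gamma)=a_g(\Gamma)$. By Lemma \ref{exist}, there is a least area surface of genus $g'$, and it is embedded by Theorem \ref{main}. The domain of any competitor has genus $\frac12(1-\chi)\leq g+\frac12$. The nearest point projection onto $\Omega$ does not increase area, so Lemma \ref{rough} shows that the competitor has area at least $a_g(\Gamma)$.
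\end{proof}

\begin{rmk}
The case $g=0$ says that no M\"obius band spanning an extreme curve has less area than the least area disk. So the Douglas condition for the M\"obius band never holds for such a curve. The corollary also shows that the surfaces of Almgren and Simon [AS], which minimize among embedded surfaces of genus $g$, minimize among all maps of genus $g$.
\end{rmk}

\section{Mean Convex Domains and Quasi-Fuchsian Manifolds}

The Euclidean metric entered Section 4 only through the maximum principle and the treatment of nonsmooth boundaries. We now give the Riemannian statements.

A {\em mean convex domain} is a compact orientable Riemannian $3$-manifold $\Omega$ whose boundary is smooth and has nonnegative mean curvature with respect to the inward normal. Let $f$ be a smooth conformal harmonic map of a compact connected Riemann surface of genus $g$ into $\Omega$, spanning $\Gamma$. We say that $f$ has {\em least area in its $\BZ_2$-homology class} if no homologous Lipschitz map of an orientable surface of genus at most $g$ has smaller area. This holds in particular when $f$ minimizes with no homological constraint.

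\begin{thm}
Let $\Omega$ be a mean convex domain and let $\Gamma\subset\partial\Omega$ be a nonempty finite union of disjoint smooth Jordan curves. Let $f:\Sigma\to\Omega$ be a separating surface of genus $g$ spanning $\Gamma$ which has least area in its $\BZ_2$-homology class. Then either $f$ lies in $\partial\Omega$, or $f$ is embedded.
\end{thm}

\begin{proof}
By the maximum principle for mean convex boundaries [MY2], either $f(\Sigma)\subset\partial\Omega$ or $f(\inte\Sigma)\subset\inte\Omega$. In the second case, apply Lemma \ref{dichotomy}. If (ii) holds, then Lemma \ref{generic} and Theorem \ref{dehn}(b), applied to $f_t$ with $\e=t^2$, give an orientable surface of genus at most $g$ which is homologous to $f$ and has area at most $|f|-\kappa ct+O(t^2)$. This is impossible for small $t$. So (i) holds, and Lemma \ref{degree} finishes the proof.
\end{proof}

\begin{rmk}
The first alternative does not occur if $\partial\Omega$ is strictly mean convex. The map $f$ is automatically separating if $H_1(\Omega;\BZ_2)=0$, for example if $\Omega$ is a ball with any mean convex metric. It is also automatically separating if $\Omega\subset\BR^3$ and $\Gamma$ bounds a region of $\partial\Omega$, because a $2$-cycle in $\BR^3$ meets every loop an even number of times.
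\end{rmk}

\begin{thm}
Let $R$ be a closed connected oriented surface and let $M=R\times\BR$ have any Riemannian metric. Let $f:\Sigma\to M$ be a conformal harmonic map of a closed connected Riemann surface of genus $g$, with $f_*[\Sigma]=[R]$ in $H_2(M;\BZ)$. If $f$ has least area among the maps of $\Sigma$ in this class, then $f$ is an embedding.
\end{thm}

\begin{proof}
Choose a compact product $M_0=R\times[-a,a]$ containing $f(\Sigma)$ in its interior. Every map of a closed surface into $M_0$ is separating.

Suppose that case (ii) of Lemma \ref{dichotomy} holds. As in the previous proof, we get an embedded closed orientable surface $S$ with $g(S)\leq g$ and $|S|<|f|$, which is nonzero in $H_2(M_0;\BZ_2)$. Some component of $S$ is nonzero in this group. That component separates the two ends of $M$, so with a suitable orientation it represents $[R]$ over $\BZ$. After adding small handles, it contradicts the minimality of $f$.

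Hence $f$ is a branched covering, of some degree $n$, of an embedded closed surface $F$. This surface separates, so it is orientable, and $[R]=\pm n[F]$ in $H_2(M;\BZ)\cong\BZ$. Therefore $n=1$.
\end{proof}

\section{Concluding Remarks}

Towers of double covers have been applied to surfaces of positive genus before, notably in [FHS] for incompressible surfaces, and by Agol, Culler and Shalen [ACS] under hypotheses on mod $2$ homology. We make no assumption on the fundamental group. What replaces it is the choice of covers in Lemma \ref{cover}, which keeps the black and white coloring at every level. The exchange and roundoff along a double curve are those of Meeks and Yau [MY1].

The separating hypothesis cannot be dropped from Theorem \ref{dehn}. For odd $k\geq3$, the composition $\BR P^2\subset\BR P^3\to L(2k,1)$ represents the nonzero class of $H_2(L(2k,1);\BZ_2)$. By Bredon and Wood [BW], an embedded surface in this class needs at least $k$ cross-caps. We do not know whether the theorem holds for {\em orientable} nonseparating surfaces of positive genus. Such an extension would contain Gabai's theorem that the singular genus of a knot equals its genus [Ga], and it would remove the separating hypothesis from Theorem 5.1.

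Finally, the surface in Theorem \ref{dehn}(a) uses each piece of $f(\Sigma)-\Sing(f)$ exactly once, but it may reverse the orientation of some pieces. This cannot be avoided, even for disks. Taylor [Ta] showed that, for integrands which depend on the orientation, an immersed disk with extreme boundary can do better than every embedded one.

\end{document}
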